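\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand\CC{\mathbb{C}}
\newcommand\RR{\mathbb{R}}
\newcommand\eps{\varepsilon}
\newcommand\fu{\mathfrak{u}}
\newcommand\tr{\operatorname{tr}}
\newcommand\Real{\operatorname{Re}}
\newcommand\Ric{\operatorname{Ric}}
\newcommand\Hess{\operatorname{Hess}}
\newcommand\dist{\operatorname{dist}}
\newcommand\PU{\operatorname{PU}}
\newcommand\CPbar{\overline{\mathbb{CP}}{}^2}

\begin{document}
\title[A Bogomolov--Miyaoka--Yau inequality]
{A Bogomolov--Miyaoka--Yau Inequality for Symplectic Four-Manifolds with One-Handles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

In this article we prove the Bogomolov--Miyaoka--Yau inequality for every closed symplectic four-manifold, up to an error which is one less than the number of one-handles. The proof uses non-abelian monopoles. As in Feehan's work \cite{Feehan}, the analytical problem is to estimate a coupled harmonic spinor when the curvature of the connection is not under control.

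\subsection{Statement of results}
Let $X$ be a closed, connected, symplectic four-manifold, with Euler characteristic $e$ and signature $\sigma$. Write $c_1^2=2e+3\sigma$, $c_2=e$ and $\chi_h=(e+\sigma)/4$, so that $3c_2-c_1^2=4(9\chi_h-c_1^2)$.

\begin{thm}\label{thm:Main}
If $X$ has a handle decomposition with at most $m$ one-handles, where $m\geq1$, then
\begin{equation}\label{eq:Main}
c_1^2(X)\leq 9\chi_h(X)+m-1.
\end{equation}
\end{thm}

There is no hypothesis on the fundamental group, and the handle decomposition need not be related to the symplectic form. Turning it upside down, one may count three-handles instead.

\begin{cor}\label{cor:One}
If $X$ has a handle decomposition with at most one one-handle, then $c_1^2(X)\leq3c_2(X)$.
\end{cor}

For complex surfaces of general type, $c_1^2\leq 3c_2$ is the theorem of Miyaoka \cite{Miyaoka} and Yau \cite{Yau}. Fintushel and Stern conjectured the same inequality for simply connected symplectic four-manifolds; see \cite{FHP} for a recent discussion. Feehan and Leness \cite{FLBMY} have a program to prove it, using $\PU(2)$ monopoles, for manifolds with a non-zero Seiberg--Witten invariant. We do not settle these conjectures, since we cannot remove the term $m-1$.

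\subsection{Applications}
In terms of Betti numbers, \eqref{eq:Main} reads
\begin{equation}\label{eq:Betti}
b^+(X)+b_1(X)\leq 2b^-(X)+2m-1.
\end{equation}
The closest earlier result is that of Hom and Lidman \cite{HL}, who used Heegaard Floer homology to show that a positive definite four-manifold with $b^+\geq2$ and no one-handles is not symplectic. By \eqref{eq:Betti}, a positive definite symplectic four-manifold with $b^+\geq 2$ needs at least $(b^++b_1+1)/2$ one-handles.

Chern numbers are multiplicative in finite covers, and this can eliminate the error term.

\begin{cor}\label{cor:Covers}
Suppose $X$ has connected covers of degrees $d_n\to\infty$ which admit handle decompositions with $o(d_n)$ one-handles. Then $c_1^2(X)\leq3c_2(X)$. This applies if a non-zero class in $H^1(X;\mathbb Z)$ is represented by a circle-valued Morse function without critical points of index one.
\end{cor}

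For the second assertion, pass to the primitive class and use the cyclic covers. Their one-handles all come from a neighborhood of one regular fiber, so their number is bounded.

\subsection{Main ideas in the proof}
We study a unitary connection $A$ on a rank-two bundle $V$, together with a one-form $\phi$ with values in $V$, that is, a spinor coupled to $S^-\otimes V$. The pair defines a $\PU(2,1)$ connection. Our equations are a real form of those of Kapustin and Witten \cite{KW}, and on K\"ahler surfaces they underlie Simpson's proof of the Miyaoka--Yau inequality \cite{Simpson}. An unperturbed solution forces $c_1(V)^2\leq3c_2(V)$. On the other hand, a version of Taubes' argument \cite{TaubesSymp} produces a solution on the tangent bundle when the perturbation is a large multiple of the symplectic form.

As the perturbation is turned off, $\phi$ may diverge. After rescaling it then converges to a two-valued harmonic one-form, a phenomenon discovered by Taubes \cite{TaubesKW}. No choice of metric excludes such forms in general: ordinary harmonic forms are examples. Our main contribution is a way to obstruct the divergence when they are present. Witten's deformation \cite{Witten} concentrates every two-valued harmonic form at the critical points of index one of a Morse function. We blow up each of these points, in such a way that the local model does not vanish along the exceptional sphere. Stokes' theorem on that sphere is then incompatible with a suitable perturbation of the Dirac equation, however small. Each blow-up costs one unit in \eqref{eq:Main}, and one unit is recovered from the case of equality.

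To apply Stokes' theorem we must show that the set near the sphere where $\phi$ is comparatively small has measure $o(\|\phi\|_{L^2}^{-2})$. This follows from a decay estimate, Proposition \ref{prop:Decay}, which assumes nothing about $F_A^-$.

Other non-abelian Seiberg--Witten equations appear in very recent announcements on smooth four-manifolds, as reported in \cite{NT}. We use none of that work.

\subsection{Outline of the article}
In \S\ref{sec:Monopoles} we introduce the equations and prove a continuation principle. Limits of divergent sequences are studied in \S\ref{sec:TwoValued}, and large perturbations in \S\ref{sec:Large}. The decay estimate is proved in \S\ref{sec:Decay} and the blow-up is constructed in \S\ref{sec:Saddle}. We prove Theorem \ref{thm:Main} in \S\ref{sec:Proof}.

\section{$\PU(2,1)$ monopoles and a continuation principle}\label{sec:Monopoles}

\subsection{The equations and a priori estimates}
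Let $(Y,g)$ be a closed, connected, oriented Riemannian four-manifold and let $V$ be a Hermitian bundle of rank two. Norms $\|\cdot\|$ are $L^2$ norms. On $\fu(V)$ put
$$
(\xi,\xi')=-\tr\xi\xi',\qquad N\xi=\xi+(\tr\xi)1_V,\qquad |\xi|_N^2=(\xi,N\xi).
$$
The eigenvalues of $N$ are $1$ and $3$. For $\phi\in\Omega^1(V)$ let $\mu(\phi)=\phi\wedge\phi^*\in\Omega^2(\fu(V))$, with symmetric polarization $\mu(\phi,\psi)$. For a unitary connection $A$ let
$$
D_A=(\sqrt2\,d_A^-,\,d_A^*):\Omega^1(V)\to\Omega^-(V)\oplus\Omega^0(V).
$$
A \emph{monopole} is a solution of
\begin{equation}\label{eq:Monopole}
D_A\phi=B\phi,\qquad F_A^++N\big(\mu(\phi)^++i\eta\big)=\Theta(\phi).
\end{equation}
Here $B:T^*Y\to\Lambda^-\oplus\Lambda^0$ is a smooth \emph{real} bundle map and $\eta$ is a real self-dual harmonic form. The term $\Theta$ is a bounded, smooth, gauge-equivariant fiberwise map; it is zero unless we say otherwise.

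If $w$ is a tangent vector with $\phi(w)\neq0$, write
$$
v=\phi(w)/|\phi(w)|,\qquad \phi^\perp=\phi-\Real\langle\phi,v\rangle\otimes v.
$$

\begin{lem}\label{lem:Algebra}
The following hold pointwise, with $\mu=\mu(\phi)$ and a universal constant $C$.
\begin{enumerate}
\item The four-form $(\mu\wedge N\mu)$ vanishes, so $2|\mu^+|_N^2=|\mu|_N^2$.
\item $|\phi(w)|\,|\phi^\perp|\leq C|w|\,|\mu|$. Thus $\mu=0$ exactly when $\phi=a\otimes v$ with $a$ a real covector.
\item If $|\phi|^2\geq C|\eta|$, then $|\mu^++i\eta|\geq|\eta|/2$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), note that $\tr(\mu\wedge\mu)=-(\phi^*\wedge\phi)^2=-(\tr\mu)^2$. For (2), we have $\mu(w,\cdot)=|\phi(w)|\big(v(\phi^\perp)^*-\phi^\perp v^*\big)$, and $z\mapsto vz^*-zv^*$ is injective on the real orthogonal complement of $v$.

For (3) we may assume $|\mu^++i\eta|\leq|\eta|$, so that $|\mu|=O(|\eta|)$. Choose a unit vector $w$ with $|\phi(w)|\geq|\phi|/2$, and a unit vector $u\in V$ Hermitian-orthogonal to $v$. Then $u^*\mu u=O(|\phi^\perp|^2)=O(|\eta|^2/|\phi|^2)$, whereas $u^*(i\eta)u=i\eta$.
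\end{proof}

The Bochner formula for one-forms, together with $\int(d_A\phi)^*\wedge d_A\phi=\int(F_A\wedge\mu)$, gives
\begin{equation}\label{eq:Bochner}
\int\langle D_A\phi,D_A\psi\rangle=\int\langle\nabla_A\phi,\nabla_A\psi\rangle+\Ric(\phi,\psi)-2\big(F_A^+,\mu(\phi,\psi)\big),
\end{equation}
where real parts are understood.

Next put $H=F_A+N\mu(\phi)$ and $G=d_A\phi$. Modulo scalars, the connection $\left(\begin{smallmatrix}A&\phi\\ \phi^*&0\end{smallmatrix}\right)$ on $V\oplus\CC$ has curvature $\left(\begin{smallmatrix}H&G\\ G^*&0\end{smallmatrix}\right)$. A monopole with $\Theta=0$ has $H^+=-3i\eta$. The Chern--Weil formula for $\Delta(V)=3c_2(V)-c_1(V)^2$ therefore becomes
\begin{equation}\label{eq:Energy}
\frac{8\pi^2}{3}\Delta(V)=\|N^{-1/2}H^-\|^2+2\|G^+\|^2-6\|\eta\|^2-2\|G^-\|^2.
\end{equation}

\begin{lem}\label{lem:Apriori}
Let $U\Subset U'$ be open sets. If $|D_A\phi-B\phi|\leq\kappa$ and $|F_A^++N\mu^+|\leq\kappa$ on $U'$, then
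$$
\sup_U|\phi|+\|\nabla_A\phi\|_{L^2(U)}+\|\mu(\phi)\|_{L^2(U)}\leq C\big(\|\phi\|_{L^2(U')}+\kappa\big),
$$
where $C$ depends only on $U$, $U'$, $g|_{U'}$ and $\sup_{U'}|B|$.
\end{lem}

\begin{proof}
Take $\psi=\zeta\phi$ in \eqref{eq:Bochner}, with $\zeta\geq0$ supported in $U'$. By Lemma \ref{lem:Algebra}(1), $-2(F_A^+,\mu)\geq c|\mu|^2-C\kappa^2$. So $u=|\phi|^2+\kappa^2$ satisfies
$$
\int\tfrac12\langle du,d\zeta\rangle+\zeta\big(|\nabla_A\phi|^2+c|\mu|^2\big)\leq\int\big(C\zeta+\langle\gamma,d\zeta\rangle\big)u
$$
for a one-form $\gamma$ with $|\gamma|\leq C$. The local maximum principle \cite[Theorem 8.17]{GT} bounds $u$, and a cutoff function $\zeta$ gives the other two bounds.
\end{proof}

\subsection{The continuation principle}\label{subsec:Continuation}
Fix $c_1(V)$, and for $\ell\geq0$ let $V_\ell$ be the bundle with $c_2(V_\ell)=e(Y)-\ell$. The index of the gauge-fixed linearization of \eqref{eq:Monopole} is
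$$
\big[2(4c_2-c_1^2)-2(e+\sigma)\big]+2\big[c_1^2-2c_2-(e-\sigma)\big]=4(c_2-e)=-4\ell,
$$
where the Chern classes are those of $V_\ell$. The brackets come from the connection and from $\phi$, respectively.

Call $(A,\phi)$ \emph{reducible} if $\phi$ takes values in a proper parallel subbundle. Irreducible pairs have trivial stabilizer. If $\phi=0$, then $\tr F_A^+=-6i\eta$. If $V=L\oplus L'$ is a parallel splitting and $\phi\in\Omega^1(L)$, then $2F_{L'}^+-F_L^+=-3i\eta$. Hence, for a given metric and $\Theta=0$, reducible monopoles occur for only countably many $\eta$.

\begin{prop}\label{prop:Continuation}
Let $(g_s,B_s,\eta_s,\Theta_s)$ and $R_s>0$ be smooth paths, $0\leq s\leq1$. Consider the monopoles with $\|\phi\|\leq R_s$ on all the bundles $V_\ell$. Suppose each is irreducible and has $\|\phi\|<R_s$. Suppose that for $s=0$ there is exactly one up to gauge, that it lies on $V_0$, and that it is non-degenerate. Then for $s=1$ there is one on some $V_\ell$.
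\end{prop}

\begin{proof}
We work with $L^p_1$ configurations, $p>4$. We use perturbations which do not record the positions of bubbles.

\emph{Perturbations.} Let $\Gamma_A=(\nabla_A^*\nabla_A+1)^{-1}$. By Kato's inequality it is a contraction on $L^\infty$. A \emph{word} is a section
$$
z(A,\phi)=f_k\Gamma_Af_{k-1}\cdots f_1\Gamma_Af_0\,\phi(w)(1+|\phi|^2)^{-1/2},\qquad k\geq0,
$$
where the complex functions $f_i$ and the vector field $w$ come from fixed countable dense sets. Each word is a smooth gauge-equivariant function of $(A,\phi)$, defined on every $V_\ell$, and bounded in $L^\infty$ by a constant.

At an irreducible pair, the words span almost every fiber of $V$. Indeed, the $L^2$ projection onto their closed span commutes with multiplication by functions and with $\Gamma_A$. So it is a bundle projection commuting with $\nabla_A^*\nabla_A$. It then commutes with the commutators $[\nabla_A^*\nabla_A,f]$, and hence is parallel. Its image contains the values of $\phi$, so it is the identity.

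Consider the countably many terms $\gamma\otimes z$ in the first equation and $\gamma'\otimes(zz'^*-z'z^*)$ in the second. Here $z,z'$ are words and $\gamma,\gamma'$ run through countable dense sets of forms. Let $\mathcal P$ be a weighted $\ell^1$ space of sums of these terms. Choose the weights so that the sums converge uniformly in $L^\infty$, and in $C^2$ on bounded sets of configurations. Their derivatives $L^p_1\to L^p$ are compact. By the preceding paragraph, their values at an irreducible pair are dense in $L^p$.

\emph{Compactness.} Take solutions with $\|\phi_n\|\leq R_{s_n}$, for convergent $s_n$ and convergent perturbations. Lemma \ref{lem:Apriori} bounds $\phi_n$ and $F_{A_n}^+$ in $L^\infty$, and $\nabla_{A_n}\phi_n$ in $L^2$. By Chern--Weil, $\ell$ and $\|F_{A_n}\|$ are bounded, and we may take $\ell$ constant. By \cite{UhlLp}, a subsequence converges modulo gauge, weakly in $L^p_{1,\mathrm{loc}}$, off a finite set; compare \cite[\S4.4]{DK} and \cite{FL1}.

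A connection with $L^2$ curvature on a punctured ball extends in a suitable gauge as an $L^2_1$ connection \cite[Theorem 2.1]{UhlChern}. As $F^+$ and $\phi$ are bounded, elliptic regularity in Coulomb gauge makes the limit an $L^p_1$ pair on a bundle $V_{\ell'}$. Only $F^-$ can concentrate, so $\ell'\geq\ell$, with equality only if there is no concentration.

The words converge boundedly almost everywhere. To see this, suppose $z_n\to z$ in this sense. Then $\Gamma_{A_n}z_n$ is bounded, and its covariant derivative is bounded in $L^2$. Any limit solves the equation defining $\Gamma_Az$ off a finite set, and a finite set has capacity zero.

Thus the limit solves the same perturbed equations on $V_{\ell'}$. If $\ell'=\ell$, elliptic estimates give strong convergence. Also $\|\phi_n\|\to\|\phi\|$, and a limit of reducible pairs is reducible.

\emph{Conclusion.} By compactness and the implicit function theorem, all the hypotheses persist under small perturbations in $\mathcal P$. By the Sard--Smale theorem, for a generic small perturbation the parametrized moduli space on $V_\ell$ is a manifold of dimension $1-4\ell$. It is therefore empty for $\ell>0$, and hence compact for $\ell=0$. It has one boundary point at $s=0$, so it has one at $s=1$. Let the perturbation tend to zero and apply compactness again.
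\end{proof}

\section{Two-valued one-forms and divergent sequences}\label{sec:TwoValued}

\subsection{Integration by parts}
We need a little of Almgren's theory of multi-valued functions \cite{DS}, in the following concrete form. A \emph{two-valued form} is a locally bounded measurable real one-form $a$, taken up to a measurable sign, such that $q=a\otimes a/|a|$ belongs to $L^2_{1,\mathrm{loc}}$. (Put $q=0$ where $a=0$.)

The map $\pm a\mapsto q$ is bi-Lipschitz, and it is a smooth embedding away from zero. So the chain rule defines a tensor $\nabla a$ almost everywhere on $\{a\neq0\}$, and we put $\nabla a=0$ elsewhere. It changes sign with $a$, and $|\nabla a|$ is comparable to $|\nabla q|$. Linear first-order equations for $a$ now make sense. For each vector field $w$, the function $|a(w)|$ is in $L^2_{1,\mathrm{loc}}$ and obeys Kato's inequality $\big|d|a(w)|\big|\leq|d(a(w))|$.

\begin{lem}\label{lem:Transfer}
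Let $Q(a,\nabla a)$ be a quadratic form with smooth, compactly supported coefficients. If $\int Q=0$ for every smooth one-form, then $\int Q=0$ for every two-valued form.
\end{lem}

\begin{proof}
Let $Q_2$ be the part of $Q$ quadratic in $\nabla a$. Testing on rapidly oscillating forms shows that $Q_2$ vanishes on decomposable tensors.

Choose finitely many vector fields $w_k$ such that $\sum a(w_k)^2=|a|^2$ for all covectors $a$, and put $u_k=a(w_k)/|a|$. The forms $a^k=u_ka=q(w_k,\cdot)$ are single-valued and in $L^2_{1,\mathrm{loc}}$, so $\int Q(a^k,\nabla a^k)=0$. Since $\sum u_k^2=1$ and $\sum u_k\,du_k=0$ where $a\neq0$,
$$
\sum_kQ(a^k,\nabla a^k)=Q(a,\nabla a)+\sum_kQ_2(du_k\otimes a)=Q(a,\nabla a)
$$
almost everywhere.
\end{proof}

Write $D=(\sqrt2\,d^-,d^*)$ for the uncoupled operator. We record two consequences.

First, the proof of Lemma \ref{lem:Apriori} applies to two-valued solutions of $Da=Ba$. Their local $L^\infty$ and $L^2_1$ norms are therefore controlled by local $L^2$ norms. A sequence of solutions bounded in $L^2_{\mathrm{loc}}$, with $B$ convergent, thus has a subsequence converging in $L^2_{\mathrm{loc}}$ to a solution. (The equation $a\otimes(Da-Ba)=0$ is affine in $\nabla q$, with coefficients continuous in $q$.)

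Second, on a closed manifold $\int da\wedge da=0$. Hence $d^-a=0$ implies $da=0$.

\subsection{Limits of monopoles}
Throughout, $R=\|\phi\|$ and $\Psi=\phi/R$, except in \S\ref{sec:Decay}, where $R$ is any positive scale. In a local orthonormal frame put $T_{ij}=\Real\langle\Psi_i,\Psi_j\rangle$.

\begin{lem}\label{lem:Limit}
Fix $g$, and let $(A_n,\phi_n)$ be monopoles with $B_n\to B$, $R_n\to\infty$ and $\sup|\eta_n|=O(R_n)$. Then $\Psi_n$ is uniformly bounded. Along a subsequence, $T_n\to a\otimes a$ in $L^2$, where $a$ is a two-valued form with $\|a\|=1$ and $Da=Ba$. Moreover:
\begin{enumerate}
\item $\Real\langle\Psi_{n,i},(\nabla_{A_n}\Psi_n)_j\rangle\to a_i(\nabla a)_j$ weakly in $L^2$;
\item $\int_S|\nabla a|^2\leq\liminf\int_S|\nabla_{A_n}\Psi_n|^2$ for every measurable set $S$;
\item $\int|\nabla_{A_n}\Psi_n|^2-2(F_{A_n}^+,\mu(\Psi_n))\to\int|\nabla a|^2$;
\item if $\sup|\eta_n|=o(R_n)$, then $R_n\|\mu(\Psi_n)\|\to0$ and $\int_S|\nabla_{A_n}\Psi_n|^2\to\int_S|\nabla a|^2$ for every $S$.
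\end{enumerate}
\end{lem}

\begin{proof}
Lemma \ref{lem:Apriori} bounds $\sup|\Psi_n|$, $\|\nabla_{A_n}\Psi_n\|$ and $R_n\|\mu(\Psi_n)\|$. So a subsequence of $T_n$ converges weakly in $L^2_1$, and almost everywhere, to some $T$. By Lemma \ref{lem:Algebra}(2), $T=a\otimes a$.

Let $P_{ij}$ be a weak limit of the one-forms in (1). It vanishes on $\{a=0\}$. The cubic $T_{ki}\Psi_l-T_{kl}\Psi_i$ vanishes where $\mu=0$, so along our sequence it tends to zero boundedly in measure. Hence $T_{ki}P_{lj}=T_{kl}P_{ij}$, which means that $P_{ij}=a_i\tau_j$ for a tensor $\tau$. We take $\tau=0$ on $\{a=0\}$. By weak lower semicontinuity,
$$
\int_S\frac{|P|^2}{|a|^2+\eps}\leq\liminf\int_S|\nabla_{A_n}\Psi_n|^2,
$$
so $\tau\in L^2$ and $\tau$ satisfies (2). Also $\nabla T_{ij}=a_i\tau_j+a_j\tau_i$. Differentiating $T/(\tr T+\eps)^{1/2}$ and letting $\eps\to0$ shows that $a$ is a two-valued form with $\nabla a=\tau$.

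Since $B_n$ and the symbol of $D$ are real, we can pass to the limit in $\Real\langle\Psi_{n,i},D_{A_n}\Psi_n-B_n\Psi_n\rangle=0$. This gives $Da=Ba$.

By \eqref{eq:Bochner}, the left side of (3) equals $\int|B_n\Psi_n|^2-\Ric(\Psi_n,\Psi_n)$. It tends to $\int|Da|^2-\Ric(a,a)$, which is $\int|\nabla a|^2$ by Lemma \ref{lem:Transfer}. Under the hypothesis of (4), the curvature term in (3) is $R_n^2\int|\mu(\Psi_n)|_N^2+o(1)$. So (4) follows from (3), and from (2) applied to $S$ and its complement.
\end{proof}

\section{Monopoles with a large perturbation}\label{sec:Large}

In this section $\eta=r\omega$, with $r$ large, and $Z=\mu(\phi)^++i\eta$.

\subsection{A gap in the size of the spinor}

\begin{lem}\label{lem:Gap}
Let $(g,B,\omega)$ range over a compact smooth family, with $\omega\neq0$ self-dual and harmonic, and let $\Theta$ be bounded independently of $r$.
\begin{enumerate}
\item For large $r$, every monopole on any $V_\ell$ with $R\leq r^{3/4}$ is irreducible and has $R<r^{3/4}$.
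\item Fix $(g,B,\omega)$ and let $\Theta=0$. Any sequence of monopoles with $r\to\infty$ and $R\geq r^{3/4}$ has $R/r\to\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
The curvature equation gives
\begin{equation}\label{eq:Square}
-2(F_A^+,\mu)=2|Z|_N^2-2(\Theta,Z)+2(F_A^+,i\eta).
\end{equation}
The integral of the last term is $-4\pi\,c_1(V)\cdot[\eta]=O(r)$. So \eqref{eq:Bochner} yields
\begin{equation}\label{eq:ZBound}
\|\nabla_A\phi\|^2+\|Z\|^2\leq C(R^2+r).
\end{equation}
A reducible pair has $|Z|\geq r|\omega|$ everywhere, which is impossible if $R\leq r^{3/4}$ and $r$ is large.

If either remaining assertion fails, there is a sequence with $r\to\infty$ and $r^{3/4}\leq R\leq Cr$. We claim that $\|Z\|=o(r)$ along a subsequence. If $R/r\to0$, as in case (1), this follows from \eqref{eq:ZBound}. Otherwise we are in case (2) and Lemma \ref{lem:Limit} applies. Its parts (2) and (3), with \eqref{eq:Square}, give $\|Z\|^2=o(R^2)$.

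By Lemma \ref{lem:Algebra}(3), the integral of $|\omega|^2$ over the set $\{|\phi|^2\geq Cr|\omega|\}$ tends to zero. A non-zero harmonic form is non-zero almost everywhere, so the measure of this set tends to zero. Off the set, $|\Psi|^2=O(r/R^2)\to0$. But $|\Psi|$ is bounded in $L^4$, by \eqref{eq:ZBound} and Kato's inequality. This contradicts $\|\Psi\|=1$.
\end{proof}

\subsection{The canonical monopole}
Now let $(g,J,\omega)$ be almost K\"ahler, and let $V_0=(TY,J)$. Let $\phi_0\in\Omega^1(V_0)$ be the identity map and let $A_0=\nabla-\frac12J\nabla J$, with curvature $F_0$. The torsion $d_{A_0}\phi_0$ is a $J$-anti-invariant two-form, hence self-dual. Also $d_{A_0}^*\phi_0=0$, because $d^*\omega=0$. Thus $D_{A_0}\phi_0=0$.

For any $V$, let $\mathcal N\subset T^*Y\otimes V$ be the bundle of unitary isomorphisms $(T_xY,J)\to V_x$. In a unitary coframe write $\phi=\sum\alpha_kdz_k+\sum\alpha'_kd\bar z_k$, and regard $\alpha,\alpha'$ as $2\times2$ matrices. The equation $\mu^++i\omega=0$ says that
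$$
\alpha\alpha^*-\alpha'\alpha'^*=1,\qquad \alpha\begin{pmatrix}0&1\\-1&0\end{pmatrix}\alpha'^*=0.
$$
So its zero set is $\mathcal N$, and it is cut out transversely. Put $\rho=\dist(\phi,\sqrt r\mathcal N)$. By Lemma \ref{lem:Algebra}(3) and scaling,
\begin{equation}\label{eq:Coercive}
|Z|^2\geq c\min(r\rho^2,r^2).
\end{equation}
Choose $\chi\in C_c^\infty(\RR)$ equal to one near $|\phi_0|^2$. Regarding $\phi^{1,0}$ as a map $V_0\to V$, define
$$
\Theta_1(\phi)=\chi(|\phi|^2)\,\phi^{1,0}F_0^+(\phi^{1,0})^*,\qquad\Theta_r(\phi)=\Theta_1(\phi/\sqrt r).
$$

\begin{prop}\label{prop:Canonical}
Let $B=0$, $\eta=r\omega$ and $\Theta=\Theta_r$, with $r$ large. Up to gauge, $(A_0,\sqrt r\phi_0)$ is the only monopole with $R\leq r^{3/4}$ on any $V_\ell$. It is non-degenerate.
\end{prop}

\begin{proof}
Let $\tilde\nabla$ be the connection on $T^*Y\otimes V$ induced by $A_0$ and $A$. It preserves types and $\mathcal N$, while $\nabla_A-\tilde\nabla$ is a fixed tensor which exchanges types. After one integration by parts, \eqref{eq:Bochner} takes the form
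$$
\|D_A\phi\|^2=\int|\tilde\nabla\phi|^2-2(F_A^+,\mu)+\Real\langle P\phi^{0,1},\tilde\nabla\phi^{1,0}\rangle+Q(\phi).
$$
Here the tensor $P$ and the gauge-invariant quadratic form $Q$ depend only on $(g,J)$.

Apply this to $(A_0,\phi_0+\psi)$ and compare the terms linear in $\psi$. It follows that the fiberwise function $Q(\phi)-2(F_0^+,\mu(\phi))$ has zero derivative at $\phi_0$. By homogeneity it also vanishes there. Therefore the gauge-invariant function
$$
\mathcal R_1(\phi)=Q(\phi)-2\big(\Theta_1(\phi),\mu^++i\omega\big)+2(F_0^+,i\omega)
$$
vanishes to second order on $\mathcal N$. It has at most quadratic growth, so $|r\mathcal R_1(\phi/\sqrt r)|\leq C\rho^2$. Also $|\phi^{0,1}|\leq\rho$.

Put $\mathcal E=F_A^++NZ-\Theta_r$. Since $\int(F_A^+,i\omega)=\int(F_0^+,i\omega)$, we obtain, for every pair on every $V_\ell$,
\begin{equation}\label{eq:Taubes}
\|D_A\phi\|^2+2\int(\mathcal E,Z)\geq\tfrac12\|\tilde\nabla\phi\|^2+2\|Z\|^2-C\|\rho\|^2.
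\end{equation}

For a monopole the left side vanishes. If $R\leq r^{3/4}$, then $\Omega=\{\rho^2>r\}$ has measure $O(r^{-1/2})$, by \eqref{eq:ZBound} and \eqref{eq:Coercive}. As $|d\rho|\leq|\tilde\nabla\phi|$, the Sobolev inequality gives
$$
\|\rho\|^2\leq Cr^{-1}\|Z\|^2+C|\Omega|^{1/2}\big(\|\tilde\nabla\phi\|^2+\|\rho\|^2\big).
$$
For large $r$, \eqref{eq:Taubes} now forces $Z=0$ and $\tilde\nabla\phi=0$. So $\phi/\sqrt r$ is a unitary isomorphism carrying $A_0$ to $A$.

Finally, let $(\dot A,\psi)$ lie in the kernel of the linearization. Along the line $(A_0+s\dot A,\sqrt r\phi_0+s\psi)$, the left side of \eqref{eq:Taubes} is $O(s^3)$. If $\psi^\nu$ is the component of $\psi$ normal to $\mathcal N$, the terms of order $s^2$ give
$$
\tfrac12\|\tilde\nabla\psi+\sqrt r\dot A\phi_0\|^2+(cr-C)\|\psi^\nu\|^2\leq0.
$$
Hence $\psi=\sqrt r\,\xi\phi_0$ and $\dot A=-d_{A_0}\xi$ for some $\xi\in\Omega^0(\fu(V_0))$. This is an infinitesimal gauge transformation. The index is zero, so the monopole is non-degenerate.
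\end{proof}

\section{A decay estimate near a non-vanishing limit}\label{sec:Decay}

Fix open sets $U\Subset U'$, relatively compact in a Riemannian four-manifold. Fix a smooth one-form $a_0$ and a vector field $w$ with $a_0(w)=1$ on $\overline{U'}$, and a bound for $\sup_{U'}|B|$.

\begin{prop}\label{prop:Decay}
There is an $\eps\in(0,1)$, depending only on these data, with the following property. Let $(A_n,R_n\Psi_n)$ be monopoles on $U'$ with $R_n\to\infty$, $\sup|\eta_n|=o(R_n)$, and
$$
\limsup\int_{U'}|T_n-a_0\otimes a_0|\leq\eps.
$$
Then the set $\{x\in U:|\Psi_n(w)|<1/2\}$ has measure $o(R_n^{-2})$.
\end{prop}

\begin{proof}
We take $n$ large and omit it. By Lemma \ref{lem:Apriori}, on a neighborhood of $\bar U$ we have $|\Psi|\leq C$ and $\int|\nabla_A\Psi|^2+R^2|\mu|^2\leq C$, where now $\mu=\mu(\Psi)$.

Fix $x\in U$, and use normal coordinates and a radial orthonormal frame on the balls $B_\rho$ about $x$. Let $c\in\RR^4$ be a covector in a fixed compact subset of $\RR^4\setminus0$ which contains a neighborhood of the values of $a_0$. Put
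$$
\Sigma_c=\{c\otimes v:|v|=1\},\qquad\delta_c=\dist(\Psi,\Sigma_c),\qquad E(\rho,c)=\rho+\rho^{-4}\int_{B_\rho}\delta_c^2.
$$

\emph{Step 1: an energy inequality.} We claim that
\begin{equation}\label{eq:Cacc}
\rho^{-2}\int_{B_{\rho/2}}|\nabla_A\Psi|^2+R^2|\mu|^2\leq CE(\rho,c).
\end{equation}
Let a prime denote projection orthogonal to $c$ in the one-form index, so that $|\Psi'|\leq\delta_c$. The map $\xi\mapsto((\xi\wedge c)^-,\langle\xi,c\rangle)$ is injective. So the Dirac equation gives
\begin{equation}\label{eq:Symbol}
|\nabla_A\Psi|\leq C|(\nabla_A\Psi)'|+C.
\end{equation}
(Solving the Dirac equation for some derivatives in terms of the others is also the mechanism of the Kato--Yau inequality in \cite{Feehan}.)

Write $\mu=\mu_1+\mu_2$, where $\mu_2=\mu(\Psi')$ and $\mu_1$ is divisible by $c$. These two forms are orthogonal, and $(\mu_1\wedge N\mu_1)=(\mu_2\wedge N\mu_2)=0$. Lemma \ref{lem:Algebra}(1) then gives $(\mu_1\wedge N\mu_2)=0$. Since $\mu(\Psi,\Psi')=\frac12\mu_1+\mu_2$,
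$$
-2\big(F_A^+,\mu(\Psi,\Psi')\big)\geq R^2\big(\tfrac12|\mu_1|_N^2+|\mu_2|_N^2\big)-C|\eta||\mu|\geq\tfrac14R^2|\mu|^2-C.
$$
Apply \eqref{eq:Bochner} to $\Psi$ and $\chi^2\Psi'$, with $\chi$ a cutoff function on $B_\rho$. This gives
$$
\int\chi^2\big(|(\nabla_A\Psi)'|^2+\tfrac14R^2|\mu|^2\big)\leq C\int\big(\chi^2+\chi|d\chi||\Psi'|\big)\big(|\nabla_A\Psi|+1\big).
$$
Together with \eqref{eq:Symbol}, this proves \eqref{eq:Cacc}.

\emph{Step 2: decay.} We claim there are $\theta,E_0,\Lambda>0$ such that, if $E=E(\rho,c)\leq E_0$ and $R\rho\geq\Lambda$, then for some $c'$
\begin{equation}\label{eq:Step}
E(\theta\rho,c')\leq E/4,\qquad|c'-c|\leq C\sqrt E.
\end{equation}
Near $\Sigma_c$, put $v=\Psi(c)/|\Psi(c)|$ and $y(\Psi)=\Real\langle\Psi,v\rangle\in\RR^4$. Extend $y$ by a cutoff to a smooth gauge-invariant function of $\Psi$. Near $\Sigma_c$ we have $\Psi=y\otimes v+\Psi^\perp$, with $|\Psi^\perp|\leq C|\mu|\leq C\delta_c$. Since $\Real\langle v,\nabla_Av\rangle=0$,
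$$
\nabla y=\Real\langle\nabla_A\Psi,v\rangle+\Real\langle\Psi^\perp,\nabla_Av\rangle.
$$
Consequently, for $c'$ in a bounded set,
\begin{gather*}
|y-c|\leq C\delta_c,\qquad|Dy|\leq C\delta_c|\nabla_A\Psi|+C,\\
\delta_{c'}\leq|y-c'|+C|\mu|+C\delta_c^2.
\end{gather*}
These also hold away from $\Sigma_c$, where $\delta_c$ is bounded below.

Rescale $B_\rho$ to the unit ball. By \eqref{eq:Cacc}, on $B_{1/2}$ the functions $y-c$ and $\delta_c$ have $L^2_1$ norm $O(\sqrt E)$, and $\mu$ has $L^2$ norm $O(\sqrt E/(R\rho))$. If $D_0$ is the Euclidean operator, $D_0y$ has $L^1$ norm $O(E)$.

Fix $\theta$ and let $E_0$ be small. By Rellich's theorem, $y-c$ is then within $\theta^3\sqrt E$ in $L^2(B_{1/2})$ of a solution of $D_0h=0$. The components of $h$ are harmonic and $\|h\|\leq C\sqrt E$. With $c'=c+h(0)$ we obtain
$$
E(\theta\rho,c')\leq\theta E+C\theta^2E+C\theta^{-4}\big((R\rho)^{-2}E+E^2\big).
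$$
Choosing $\theta$, and then $E_0$ and $\Lambda$, proves \eqref{eq:Step}.

\emph{Step 3: the exceptional set.} Lemma \ref{lem:Algebra}(2) gives $\delta_c\leq C(|T-c\otimes c|+|\mu|)$. Hence
$$
E(\rho_1,a_0(x))\leq C\rho_1+C\rho_1^{-4}\eps+o(1).
$$
Choose $\rho_1$ and then $\eps$ small, and iterate \eqref{eq:Step} down to the first radius $\rho<\Lambda/R$. The covectors stay as close to $a_0(x)$ as we wish. The number of steps tends to infinity with $n$. So at this radius $E=o(1)$, uniformly in $x$, and $c(w)\geq3/4$ on $B_\rho$.

Let $S=\{|\Psi(w)|<1/2\}$. Then $|S\cap B_\rho|\leq CE\rho^4$. Similarly, the function $(5/8-|\Psi(w)|)_+$ vanishes on at least half of $B_\rho$. The Sobolev--Poincar\'e inequality for this function gives $|S\cap B_\rho|^{1/2}\leq C\int_{B_\rho}(|\nabla_A\Psi|^2+1)$. Combining the two bounds,
$$
|S\cap B_\rho|\leq C\sqrt E\,\rho^2\int_{B_\rho}\big(|\nabla_A\Psi|^2+1\big).
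$$
Sum over a cover of $U$ by such balls with bounded overlap.
\end{proof}

\section{Blowing up the critical points of index one}\label{sec:Saddle}

Given a function $f$, put $d\nu=e^{-f}d\mathrm{vol}$ and $\delta_fa=d^*a+a(\nabla f)$. Call a two-valued form \emph{$f$-harmonic} if $da=0$ and $\delta_fa=0$.

\subsection{The local model}
We use a variant of LeBrun's ansatz \cite{LeBrun}. The quotient of $\RR^4$ by rotations of the last two coordinates is the half-space $\{(x_1,x_2,\varrho):\varrho\geq0\}$, with flat metric $g_0$. Choose an interior point $o$, and let $d_o$ be the distance to it.

Over the complement of $o$, take a circle bundle of degree $\pm1$ around $o$. Choose a connection form $\vartheta$, of period $2\pi$, which is
\begin{itemize}
\item trivial outside a compact set,
\item pulled back from the boundary plane near $\varrho=0$, and
\item the Hopf connection near $o$.
\end{itemize}
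Choose a positive function $W$ equal to $\varrho/(2d_o)$ near $o$, and equal to $1$ outside a small ball about $o$. Set
$$
g_M=Wg_0+W^{-1}\varrho^2\vartheta^2.
$$

Collapse the circles over $\varrho=0$ and add a point over $o$, also called $o$. The result is a smooth Riemannian manifold $M$. Indeed, near $\varrho=0$ the metric is that of a Hermitian line bundle with connection. Near $o$ it is $\varrho$ times the flat metric $(2d_o)^{-1}g_0+2d_o\vartheta^2$.

Outside a compact set $M$ is Euclidean $\RR^4$. The preimage of the segment from $o$ to the boundary is a sphere of square $\pm1$, and the preimage of a large half-ball is a tubular neighborhood of this sphere. We choose the sign so that $M=\RR^4\#\CPbar$. The function and the one-form
$$
f=\tfrac12(-x_1^2+x_2^2+\varrho^2),\qquad a_0=e^{-x_1^2/2}dx_1
$$
are smooth on $M$, and $a_0$ vanishes only at $o$.

\begin{lem}\label{lem:Liouville}
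Every two-valued $f$-harmonic form on $M$ with $\int|a|^2d\nu<\infty$ equals $\pm\lambda a_0$ for a constant $\lambda\geq0$.
\end{lem}

\begin{proof}
Let $\xi$ generate the circle action, which preserves $g_M$ and $f$, and put $u=a(\xi)$. For smooth forms and compactly supported $\chi$,
$$
\int\langle\mathcal L_\xi a,d(\chi^2u)\rangle\,d\nu=-\int(\delta_fa)\,\xi(\chi^2u)\,d\nu.
$$
By Lemma \ref{lem:Transfer} this holds for our form, for which $\mathcal L_\xi a=du$. Hence $\int\chi^2|du|^2d\nu\leq4\int|d\chi|^2u^2d\nu$. At infinity $|u|\leq|x||a|$, so cutoffs $\chi(x/L)$ with $L\to\infty$ show that $|u|$ is constant. The constant is zero, because $|x|^{-2}$ is not $\nu$-integrable at infinity. Thus $a(\xi)=0$ and $\mathcal L_\xi a=0$, and $a$ descends to the half-space.

For forms pulled back from the half-space, the weighted norm is $2\pi\int|a|_{g_0}^2\varrho e^{-f}d\mathrm{vol}_{g_0}$. The equations are $da=0$ and $d^*_{g_0}(\varrho e^{-f}a)=0$. None of these involves $W$ or $\vartheta$. So $a$ determines a two-valued $f$-harmonic form $\tilde a$, of finite weighted norm, on flat $\RR^4$ minus the plane $\varrho=0$ and the circle over $o$. Since $|\tilde a|^2=W|a|^2$, this form is locally bounded near the plane, and $|\tilde a|^2=O(1/d_o)$ near the circle.

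On flat $\RR^4$ and for $j\geq2$, we have $\partial_j\delta_fa=\delta_f\partial_ja+a_j$ for smooth $a$. Pair this with $\chi^2a_j$, integrate by parts, and use Lemma \ref{lem:Transfer}. Since $\partial_j\tilde a=d\tilde a_j$, we get
$$
\int\big(\langle d\tilde a_j,d(\chi^2\tilde a_j)\rangle+\chi^2\tilde a_j^2\big)d\nu=0,
\quad\text{hence}\quad
\int\chi^2\tilde a_j^2\,d\nu\leq\int|d\chi|^2\tilde a_j^2\,d\nu,
$$
for $\chi$ compactly supported off the plane and the circle. Use logarithmic cutoffs near the plane (codimension two) and the circle (codimension three), and a linear cutoff at infinity. The right side tends to zero, so $\tilde a_j=0$ for $j\geq2$. The equations now say that $e^{x_1^2/2}|\tilde a_1|$ has zero gradient.
\end{proof}

The exceptional sphere can be moved off $o$. So we may fix open sets $U\Subset U'\Subset M\setminus\{o\}$ and a closed two-form $\beta$, supported in $U$, which is Poincar\'e dual to that sphere. Then
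\begin{equation}\label{eq:Negative}
\|\beta^+\|^2-\|\beta^-\|^2=-1.
\end{equation}
Fix also a vector field $w$ with $a_0(w)=1$ on $\overline{U'}$.

\subsection{Concentration of two-valued forms}
Let $F$ be a Morse function on $X$ with exactly $m$ critical points of index one, all at level zero. Choose a metric $g_X$ which is Euclidean near each critical point, in coordinates where $F=\mathrm{const}+\frac12\sum\epsilon_ix_i^2$ with $\epsilon_i=\pm1$.

For large $k$, take the metric $kg_X$ and the function $f=kF$, and insert the model $M$ at each critical point of index one. This gives a metric $g_k$ and a function $f$ on
$$
Y=X\#m\CPbar.
$$
Let $U_j,U_j',\beta_j$ be the copies of $U,U',\beta$, for $1\leq j\leq m$. We keep the names $a_0$ and $w$ on each copy. For $0\leq t\leq1$, define $B_t$ so that $D_A\phi=B_t\phi$ reads
\begin{equation}\label{eq:Bt}
d_A^-\phi=t\sum_{j=1}^m\beta_j^-\otimes\phi(w),\qquad d_A^*\phi+\phi(\nabla f)=0.
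\end{equation}
On $U_j'$, neither the metric nor $B_t$ depends on $k$.

\begin{prop}\label{prop:Concentration}
Given $\eps'>0$, there are $k$ and $t_0\in(0,1]$ with the following property. For every non-zero two-valued solution of $Da=B_ta$ on $(Y,g_k)$ with $0\leq t\leq t_0$, there are $\lambda_j\geq0$, with $\lambda^2=\sum\lambda_j^2>0$, such that
\begin{equation}\label{eq:Close}
\sum_j\int_{U_j'}|a\otimes a-\lambda_j^2a_0\otimes a_0|<\eps'\lambda^2.
\end{equation}
\end{prop}

\begin{proof}
The conclusion is an open condition on $a$. By the compactness noted after Lemma \ref{lem:Transfer}, it suffices to find a $k$ for which it holds when $t=0$. In that case $a$ is $f$-harmonic. Normalize $\int|a|^2d\nu=1$ and put $b=e^{-f/2}a$. For a smooth function $\chi$, the weighted Bochner formula and Lemma \ref{lem:Transfer} give
\begin{multline}\label{eq:Witten}
\int|d\chi|^2|b|^2=\int\big(|d(\chi a)|^2+|\delta_f(\chi a)|^2\big)d\nu\\
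=\int|\nabla(\chi b)|^2+\big(\tfrac14|df|^2-\tfrac12\tr\Hess f\big)|\chi b|^2+(\Hess f+\Ric)(\chi b,\chi b).
\end{multline}

The Hessian and the Ricci curvature are bounded independently of $k$. Let $L$ be large, and then $k$ large. Outside the balls of radius $L$ about the critical points of $F$ we have $|df|\geq L$. So the right side is at least $\|\chi b\|^2$ if $\chi$ is supported there.

Suppose next that $\chi$ is supported in the chart about a critical point of index $\iota\neq1$. The lowest eigenvalue of $d^*d+|x|^2/4$ on $\RR^4$ is $2$. By Kato's inequality, the $i$th component contributes at least $(\iota+\epsilon_i)\|\chi b_i\|^2$, and $\iota+\epsilon_i\geq1$. So again the right side is at least $\|\chi b\|^2$.

Take a partition $\sum\chi^2=1$ with $|d\chi|\leq C/L$, subordinate to the balls of radius $2L$ and the exterior region. By \eqref{eq:Witten}, the balls at the points of index one carry at least $1-C/L^2$ of $\int|b|^2$. Fix $L$ so that this exceeds $1/2$.

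Any sequence of such forms with $k\to\infty$ therefore has a subsequence converging, on each copy of $M$, to an $f$-harmonic form of finite norm. The limits are not all zero. By Lemma \ref{lem:Liouville} they are $\pm\lambda_ja_0$. So \eqref{eq:Close} holds for all large $k$.
\end{proof}

\section{An obstruction to divergence and proof of Theorem \ref{thm:Main}}\label{sec:Proof}

\subsection{The obstruction}
Let $\eps$ be the constant of Proposition \ref{prop:Decay} for the model data. Let $\kappa\leq m^{-1/2}$ be a small constant, depending only on $m$ and the model, to be fixed in the next proof. Choose $k$ and $t_0$ by Proposition \ref{prop:Concentration}, with $\eps'=\eps\kappa^2$.

Consider a sequence of monopoles on $(Y,g_k)$ with
\begin{equation}\label{eq:Sequence}
B=B_t,\quad0<t\leq t_0,\qquad R\to\infty,\qquad\sup|\eta|=o(R).
\end{equation}
We omit the index of the sequence and pass freely to subsequences. Let $a$ be the limit given by Lemma \ref{lem:Limit}, and let $\lambda_j,\lambda$ be as in \eqref{eq:Close}. Call $j$ \emph{dominant} if $\lambda_j\geq\kappa\lambda$. At least one index is dominant.

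For dominant $j$, Proposition \ref{prop:Decay} applies to $\Psi/\lambda_j$. With Lemma \ref{lem:Limit}(4), it gives
\begin{equation}\label{eq:Small}
|S_j|=o(R^{-2}),\qquad R\|\mu(\Psi)\|\to0,
\end{equation}
where $S_j=\{x\in U_j:|\Psi(w)|<\lambda_j/2\}$. On $U_j$ define the Lipschitz section
$$
v=\frac{\Psi(w)}{\max(|\Psi(w)|,\lambda_j/2)}.
$$
Then $|v|\leq1$, and $\nabla_Av$ is bounded in $L^2(U_j)$. Off $S_j$ we have $|v|=1$ and, by Lemma \ref{lem:Algebra}(2), $|\phi^\perp|=O(R|\mu(\Psi)|)$. Hence
\begin{equation}\label{eq:Perp}
\|\phi^\perp\|_{L^2(U_j\setminus S_j)}\to0.
\end{equation}

\begin{prop}\label{prop:Obstruction}
There is no sequence \eqref{eq:Sequence}, on bundles with $\Delta(V)\leq0$, for which $\inf tR>0$ and $\sup|\eta|=o(tR)$.
\end{prop}

\begin{proof}
Suppose there is one, and let $j$ be dominant. Apply Stokes' theorem to $\Real\langle\phi,v\rangle\wedge\beta_j$. Since $\Real\langle v,\nabla_Av\rangle=0$ off $S_j$,
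$$
\Big|\int\Real\langle G,v\rangle\wedge\beta_j\Big|\leq C\int_{U_j\setminus S_j}|\phi^\perp||\nabla_Av|+CR\int_{S_j}|\nabla_Av|.
$$
The right side tends to zero by \eqref{eq:Small} and \eqref{eq:Perp}. By \eqref{eq:Bt}, the integral on the left is
$$
\int\big\langle\Real\langle G^+,v\rangle,\beta_j^+\big\rangle-tR\int|\beta_j^-|^2\Real\langle\Psi(w),v\rangle.
$$

Since $\Delta(V)\leq0$, the identity \eqref{eq:Energy} gives $\|G^+\|^2\leq\|G^-\|^2+3\|\eta\|^2$. So we may assume that $\|G^+\|_{L^2(U_j)}/(tR)\to\gamma_j$ for every $j$, and then
\begin{gather}
\sum_j\gamma_j^2\leq\sum_j\int|\beta_j^-|^2|a(w)|^2,\label{eq:Upper}\\
\int|\beta_j^-|^2|a(w)|\leq\|\beta^+\|\gamma_j\quad\text{for dominant }j.\label{eq:Lower}
\end{gather}

In the rest of the proof, $C$ depends only on $m$ and the model. By \eqref{eq:Close} and \eqref{eq:Upper},
$$
\Big(\sum_j\gamma_j^2\Big)^{1/2}\leq(\|\beta^-\|+C\kappa)\lambda.
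$$
By \eqref{eq:Close}, \eqref{eq:Lower} and the inequality $\big||a(w)|-\lambda_j\big|\leq|a(w)^2-\lambda_j^2|^{1/2}$,
$$
\lambda_j\|\beta^-\|^2\leq\|\beta^+\|\gamma_j+C\kappa\lambda.
$$
This last inequality is trivial if $j$ is not dominant. Take its $\ell^2$ norm over $j$ and divide by $\lambda$, to get
$$
\|\beta^-\|^2\leq\|\beta^+\|\,\|\beta^-\|+C\kappa.
$$
We fix $\kappa$ so small that this contradicts \eqref{eq:Negative}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:Main}}
Suppose first that $b^+(X)=1$. Then $b_1$ is even, because $X$ is almost complex, and $b_1\leq m$. So $9\chi_h-c_1^2=b^--b_1/2\geq1-m$, as required.

Now let $b^+(X)\geq2$, and suppose that \eqref{eq:Main} fails. Adding cancelling pairs, we may assume there are exactly $m$ one-handles. Identify $Y$ with a symplectic blow-up of $X$, with symplectic form $\omega$, and let $V_0=(TY,J)$. Then
$$
\Delta(V_\ell)=4\big(9\chi_h(X)-c_1^2(X)+m\big)-3\ell\leq0,\qquad c_1(V_\ell)\cdot[\beta_j]=\pm1.
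$$

\emph{Step 1: existence.} Join an almost K\"ahler metric to $g_k$ by a path $g_s$. Let $\omega_s$ be the self-dual part of the $g_s$-harmonic representative of $[\omega]$. It is non-zero because $[\omega]^2>0$.

For large $r$, start from the data of Proposition \ref{prop:Canonical} and scale $\Theta_r$ to zero. Then follow the path $(g_s,B_s,r\omega_s)$ to $(g_k,B_{t_0},r\omega_1)$, with any interpolation $B_s$. By Lemma \ref{lem:Gap}(1), the hypotheses of Proposition \ref{prop:Continuation} hold along the way, with radius $r^{3/4}$.

At the endpoint there is no monopole with $R\geq r^{3/4}$, if $r$ is large. Otherwise Lemma \ref{lem:Gap}(2) would give a sequence with $R/r\to\infty$, contrary to Proposition \ref{prop:Obstruction}. So there we may increase the radius at will.

Fix such an $r$, with $r\omega_1$ outside the countable set of forms which admit reducible monopoles. Since $b^+\geq2$, we can join $r\omega_1$, avoiding that set, to a form $\eta_n$ with $\sup|\eta_n|\leq1/n$. At the same time decrease $t$ to $t_n=t_0/n$. On this compact path $t$ is bounded below, so Proposition \ref{prop:Obstruction} bounds $R$ for all monopoles on all $V_\ell$. Proposition \ref{prop:Continuation} now gives a monopole for the data $(g_k,B_{t_n},\eta_n)$, on some $V_\ell$.

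\emph{Step 2: the energy tends to zero.} By Proposition \ref{prop:Obstruction} once more, $t_nR_n\to0$. Hence $\|G^-\|\to0$. Since $\Delta(V_\ell)\leq0$, the identity \eqref{eq:Energy} gives
\begin{equation}\label{eq:Flat}
\|H\|+\|G\|\to0.
\end{equation}
We show that this is incompatible with $c_1(V_\ell)\cdot[\beta_j]=\pm1$.

\emph{Step 3: the case of bounded $R$.} Here $\phi$ is uniformly bounded, so $F_A=H-N\mu(\phi)$ does not concentrate. As in \S\ref{subsec:Continuation}, a subsequence converges to a monopole with $H=0$ and $G=0$. The associated connection on $V\oplus\CC$ is projectively flat. The degree of this rank-three bundle on an exceptional sphere is then divisible by three, a contradiction.

\emph{Step 4: the case $R\to\infty$.} Now \eqref{eq:Sequence} holds. Fix a dominant index $j$. We first claim that
\begin{equation}\label{eq:Parallel}
\|\nabla_Av\|_{L^2(U_j)}\to0.
\end{equation}
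Let $\tau=\Real\langle\nabla_A\Psi,v\rangle$ on $U_j\setminus S_j$, and $\tau=0$ on $S_j$. Choose the sign of $a$ on $U_j$ so that $a(w)\geq\lambda_j/2$. By Lemma \ref{lem:Limit}(1), $\tau\to\nabla a$ weakly in $L^2(U_j)$. By Lemma \ref{lem:Limit}(4),
$$
\int_{U_j}|\nabla_A\Psi-\tau\otimes v|^2=\int_{U_j}|\nabla_A\Psi|^2-|\tau|^2\to0.
$$
Off $S_j$ we have $|\nabla_Av|=O(|\nabla_A\Psi-\tau\otimes v|+|\Psi^\perp|)$. On $S_j$ we have $|\nabla_Av|=O(|\nabla_A\Psi|+1)$. This proves \eqref{eq:Parallel}.

Stokes' theorem for $(v^*\nabla_Av)\wedge\beta_j$ now gives $\int v^*F_Av\wedge\beta_j\to0$. Off $S_j$ we have $\tr\mu(\phi)-v^*\mu(\phi)v=O(|\phi^\perp|^2)$. Since $F_A=H-\mu(\phi)-\tr\mu(\phi)$, it follows that
$$
2\tr F_A-3v^*F_Av=O(|H|+|\phi^\perp|^2)\quad\text{on }U_j\setminus S_j.
$$
This tends to zero in $L^1$, by \eqref{eq:Perp} and \eqref{eq:Flat}. Also $\|F_A\|=O(R)$, so $\int_{S_j}|F_A|\to0$ by \eqref{eq:Small}. Therefore $\int\tr F_A\wedge\beta_j\to0$. But this integral equals $-2\pi i\,c_1(V_\ell)\cdot[\beta_j]=\pm2\pi i$. This contradiction proves Theorem \ref{thm:Main}. \qed

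\subsection{Remarks on the result}
For $b^+\geq2$, the symplectic structure enters only through Proposition \ref{prop:Canonical}, which provides an odd count of monopoles for a large perturbation. We have not proved the corresponding statement for general Seiberg--Witten basic classes.

The term $m-1$ arises because we use a separate exceptional sphere at each place where a two-valued harmonic form can concentrate. By Corollary \ref{cor:One}, the conjecture of Fintushel and Stern would follow if every simply connected symplectic four-manifold had a handle decomposition with at most one one-handle. We do not know whether this is so.

\end{document}
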